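\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{nthm}{Theorem}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Ga{\Gamma}
\def\La{\Lambda}
\def\HH{\mathbf{H}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\cL{\mathcal{L}}
\def\cR{\mathcal{R}}
\def\ew{\mathsf{w}}
\def\ee{\mathsf{e}}
\def\es{\mathsf{s}}
\def\en{\mathsf{n}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sub}{Sub}

\title{Amenable hyperbolic manifolds without finite-volume approximations}
\author{Claude}
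\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every sufficiently large dimension, we construct a unimodular random hyperbolic manifold which is quasi-isometric to the Euclidean plane and is not a Benjamini--Schramm limit of finite-volume hyperbolic orbifolds. Almost surely, it is not even a geometric limit of such orbifolds. We also find a regular cover of a closed hyperbolic manifold, with amenable deck group, which is not a limit in either sense. Thus the Aldous--Lyons problem for hyperbolic manifolds has a negative answer already in the amenable case.
\end{abstract}

\section{Introduction}

Local limits have become a standard tool in the study of locally symmetric spaces of large volume. The notion was introduced for graphs by Benjamini--Schramm \cite{BS}, and was carried over to lattices in Lie groups by Abert et al.\ \cite{7s}. A lattice in a simple Lie group $G$, conjugated at random, is an {\em invariant random subgroup} (IRS), that is, a conjugation-invariant probability measure on the space of closed subgroups of $G$. Discrete torsion-free IRSs correspond to unimodular random locally symmetric manifolds, and weak convergence corresponds to Benjamini--Schramm convergence \cite{AB}. An IRS is {\em co-sofic} if it is a weak limit of IRSs supported on lattices.

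Aldous--Lyons \cite{AL} asked whether every unimodular random graph is a limit of finite graphs. The geometric form of their problem asks whether every discrete IRS of a simple Lie group is co-sofic; see \cite[Question 5]{7sII} and \cite[\S6]{GelICM}. In higher rank the answer is positive, by the Stuck--Zimmer theorem (see \cite{7s}). For graphs it is negative, by work of Bowen, Chapman, Lubotzky and Vidick \cite{BCLV,BCV}. Using the recently discovered non-sofic groups, Gelander \cite{Gel} obtained a negative answer in rank one:

\begin{nthm}[Gelander]
Let $G$ be a connected simple Lie group of real rank one with finite center.
\begin{enumerate}[label=(\roman*)]\itemsep0em
\item Let $H$ be an infinite normal subgroup of a uniform lattice $\Ga<G$. If the IRS induced by $H$ is co-sofic, then $\Ga/H$ is sofic.
\item Consequently, $G$ has a discrete IRS which is not co-sofic.
\end{enumerate}
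\end{nthm}

The obstruction here is combinatorial. The manifold cannot be approximated because the Cayley graph on which it is modeled cannot be. This leaves open whether the geometry contributes an obstruction of its own, and in particular whether the converse of (i) holds. The first case to decide is the amenable one. For graphs this case presents no difficulty, as large F{\o}lner sets are already finite approximations. A F{\o}lner set in a hyperbolic manifold, however, has a boundary, and one has to close it up while keeping the curvature constant.

We prove that this can be impossible, even for manifolds of quadratic volume growth. From now on, $G=\SO_0(n,1)$ is the group of orientation-preserving isometries of the real hyperbolic space $\HH^n$.

\begin{maintheorem}\label{thm:plane}
For every sufficiently large $n$, there exist a torsion-free uniform lattice $\Ga<G$ and an ergodic IRS $\mu$ of $G$ such that $\mu$-almost every $H$ is conjugate to a subgroup of $\Ga$ and satisfies:
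\begin{enumerate}[label=(\roman*)]\itemsep0em
\item The manifold $H\backslash\HH^n$ is quasi-isometric to $\R^2$, and
\item $H$ is not a limit of lattices of $G$ in the Chabauty topology.
\end{enumerate}
In particular, $\mu$ is singular with respect to every co-sofic IRS.
\end{maintheorem}

Our second result shows that the converse of part (i) of Gelander's theorem is false.

\begin{maintheorem}\label{thm:regular}
For every sufficiently large $n$, there exist a torsion-free uniform lattice $\Ga<G$ and a normal subgroup $H\lhd\Ga$ such that $\Ga/H$ is elementary amenable and $H$ is not a Chabauty limit of lattices. In particular, the IRS induced by $H$ is not co-sofic.
\end{maintheorem}

In both statements, the approximating lattices are allowed to be non-uniform, to have torsion, and to be incommensurable with $\Ga$. The proofs use neither non-sofic groups nor the results of \cite{BCLV,BCV}. They do require the dimension to be large; see Remark \ref{rem:dim}.

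The obstruction is a pair of subgroups $N\lhd A$ of $\Ga$, where $N$ is finitely generated and $A/N$ has no nontrivial finite quotient. We show in \S\ref{sec:proof} that a subgroup of $\Ga$ which contains $N$ and is a limit of lattices must contain $A$. For approximation by finite index subgroups of a fixed discrete group, obstructions of this kind appear in Becker--Lubotzky--Thom \cite{BLT}. In a Lie group one must also control the deformations of $N$.

The pair is built in \S\ref{sec:construction}. We first use an aperiodic tile set, a variant of those of Robinson \cite{Rob} and Ollinger \cite{Oll}, to produce a finitely presented group which has no nontrivial finite quotient and has a measure-preserving action with orbits quasi-isometric to $\Z^2$. We then realize this group as $A/N$ by a version of the Rips construction \cite{Rips}. The use of right-angled polygons in that construction is due to Wise \cite{Wise}, and convex cocompact actions of polygons of finite groups on hyperbolic spaces were constructed by Bourdon and by Kapovich (see \cite{Kap}). We need such an action inside an arithmetic lattice, and we give an explicit one.

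\section{Preliminaries}\label{sec:prelim}

Let $\Sub(G)$ be the compact metrizable space of closed subgroups of $G$ with the Chabauty topology. A sequence $H_j$ converges to $H$ if every element of $H$ is a limit of elements $h_j\in H_j$, and every accumulation point of a sequence $h_j\in H_j$ lies in $H$. For discrete groups this is geometric convergence of the framed quotient orbifolds. We write $\cL\subset\Sub(G)$ for the closure of the set of lattices. Since $\cL$ is closed, every co-sofic IRS gives it full measure.

Suppose that a lattice $\Ga<G$ acts on a standard probability space $\Omega$, preserving the measure. The induced $G$-space $(G\times\Omega)/\Ga$ carries an invariant probability measure, and the stabilizer of the class of $(g,\omega)$ is $g\Ga_\omega g^{-1}$. The law of this stabilizer is the {\em induced IRS}. It is ergodic if the action on $\Omega$ is. Likewise, the IRS induced by $H\lhd\Ga$ is the law of $gHg^{-1}$ for a random $g\Ga\in G/\Ga$.

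The following fact is standard. Note that $N$ need not be finitely presented.

\begin{lemma}\label{lem:lift}
Suppose that $\La_j\to H$ in $\Sub(G)$, where $H$ is discrete, and let $N<H$ be finitely generated. Then, for large $j$, there are homomorphisms $\rho_j:N\to\La_j$ which converge pointwise to the inclusion.
\end{lemma}

\begin{proof}
For small $r>0$, the compact set $\{\exp Y: r\le\|Y\|\le 2r\}$ misses $H$, so it misses $\La_j$ for large $j$. Every $\exp Y$ with $0<\|Y\|<r$ has a power in this set. Hence some identity neighborhood meets $\La_j$ trivially for all large $j$.

Let $s_1,\dots,s_k$ generate $N$, and choose $s_{i,j}\in\La_j$ converging to $s_i$. A relator of $N$, evaluated at $(s_{1,j},\dots,s_{k,j})$, tends to the identity, and so equals the identity for large $j$. By the Hilbert basis theorem, finitely many relators cut out $\mathrm{Hom}(N,G)$ in $G^k$. Thus $s_i\mapsto s_{i,j}$ defines a homomorphism for large $j$.
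\end{proof}

The {\em translation length} of $g\in G$ is $\ell(g)=\inf_x d(x,gx)$. It equals the logarithm of the spectral radius of the matrix $g$, and it is positive exactly when $g$ is loxodromic.

\begin{theorem}[Breuillard--Fujiwara {\cite[Theorem 1.4]{BF}}]\label{thm:BF}
There is a constant $c$ such that every finite set $S$ of isometries of $\HH^n$ satisfies
\[
\inf_{x\in\HH^n}\max_{s\in S}d(x,sx)\le \max_{g\in S\cup S^2}\ell(g)+c .
\]
\end{theorem}

Let $q\ge3$. Up to isomorphism, there is a unique simply connected complex of regular right-angled hyperbolic octagons in which every vertex link is the complete bipartite graph $K_{q,q}$. This is {\em Bourdon's building} $I_{8,q}$; see \cite{Bou}.

\begin{theorem}[Haglund \cite{Hag}]\label{thm:Hag}
Any two uniform lattices in the automorphism group of $I_{8,q}$ have conjugate subgroups of finite index.
\end{theorem}

Finally, consider a quadratic form of signature $(n,1)$ over a totally real number field other than $\Q$, all of whose other Galois conjugates are definite. Its integral isometries form a uniform lattice, and lattices commensurable with one of these are called {\em standard}.

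\begin{theorem}[Bergeron--Haglund--Wise \cite{BHW}]\label{thm:BHW}
Let $A$ be a geometrically finite subgroup of a torsion-free standard uniform lattice $\Ga_1<G$. Then there are a finite index subgroup $\Ga<\Ga_1$ containing $A$ and a retraction $\Ga\to A$.
\end{theorem}

\section{Main construction}\label{sec:construction}

This section proves two independent statements.

\begin{proposition}\label{prop:Q}
There is a finitely presented group $Q$ with no proper subgroup of finite index, which has an ergodic probability-measure-preserving action all of whose Schreier graphs are quasi-isometric to $\Z^2$.
\end{proposition}

\begin{proposition}\label{prop:rips}
Let $Q$ be a finitely presented group. For every sufficiently large $n$, there are a torsion-free uniform lattice $\Ga<G$, a subgroup $A<\Ga$, and a homomorphism $\theta:\Ga\to Q$ such that $\theta(A)$ has finite index in $Q$ and $N=A\cap\ker\theta$ is finitely generated and non-elementary.
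\end{proposition}

\subsection{Tilings with values in a group}

We place tiles at the vertices of the square grid $\Z^2$ and colors on its edges. A {\em signal} is a pair $(c,p)\in\Z/4\times\Z/2$, and we call $c$ its {\em counter}. A {\em junction} is a quadruple $(\ew,\ee,\es,\en)$ of signals of one of the following three kinds, where $p,p',k\in\Z/2$ and $c\in\Z/4$:
\[
\begin{array}{l|cccc|l}
 &\ew&\ee&\es&\en&\text{condition}\\ \hline
\text{cross}&(2p',p)&(2p'+1,p)&(2p,p')&(2p+1,p')&\\
\text{horizontal}&(c,p)&(c,p)&(2k-1,p')&(2k,p')&k=1\Rightarrow c\equiv p' \bmod 2\\
\text{vertical}&(2k-1,p)&(2k,p)&(c,p')&(c,p')&k=1\Rightarrow c\equiv p \bmod 2
\end{array}
\]
A {\em tile} is a junction together with a {\em parity} $\pi\in(\Z/2)^2$. We require the junction to be a cross if $\pi=(1,1)$, horizontal if $\pi=(1,0)$, and vertical if $\pi=(0,1)$. There is no requirement if $\pi=(0,0)$. Let $T$ be the finite set of tiles. A tile $t$ is determined by its four {\em colors}
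\[
\mathrm{west}(t)=(\pi-e_1,\ew),\quad \mathrm{east}(t)=(\pi,\ee),\quad
\mathrm{south}(t)=(\pi-e_2,\es),\quad \mathrm{north}(t)=(\pi,\en),
\]
where $e_1,e_2$ is the standard basis of $\Z^2$.

These tiles record binary counting. For a nonzero $2$-adic integer $x\in\Z_2$, let $v(x)$ be its valuation and $p(x)$ its binary digit in position $v(x)+1$. Write $\lfloor x/2^v\rfloor$ for the result of deleting the lowest $v$ digits of $x$. Let $D=(\Z_2\setminus\Z)^2$. For $\xi=(x,y)\in D$, let $t(\xi)$ have parity $\xi\bmod2$ and signals
\begin{align*}
\ew&=\big(\lfloor (x-1)/2^{v(y)}\rfloor,\,p(y)\big),& \ee&=\big(\lfloor x/2^{v(y)}\rfloor,\,p(y)\big),\\
\es&=\big(\lfloor (y-1)/2^{v(x)}\rfloor,\,p(x)\big),& \en&=\big(\lfloor y/2^{v(x)}\rfloor,\,p(x)\big),
\end{align*}
with counters read modulo $4$. If $v(x)=v(y)$, this is a cross with $p=p(y)$ and $p'=p(x)$. If $v(x)<v(y)$, it is a horizontal junction: here $k=1$ means that $v(y)=v(x)+1$, and then $\lfloor x/2^{v(y)}\rfloor\equiv p(x)\bmod 2$. Symmetrically, it is vertical if $v(x)>v(y)$. Thus $t(\xi)\in T$, and by definition
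\begin{equation}\label{eq:match}
\mathrm{east}(t(\xi))=\mathrm{west}(t(\xi+e_1)),\qquad \mathrm{north}(t(\xi))=\mathrm{south}(t(\xi+e_2)).
\end{equation}

We need a strong form of the aperiodicity of $T$. Let $\Sigma=\Alt(\{1,\dots,6\})$. If $U$ is a finite set, $V\subset U$ and $\sigma\in\Sigma$, let $\sigma_V\in\Sigma^U$ be the function equal to $\sigma$ on $V$ and to $1$ elsewhere. Given a homomorphism $\Phi:\Sigma^U\to P$ to a group $P$, call $u\in U$ {\em active} if $\Phi$ is nontrivial on the factor indexed by $u$. For a map $f:U\to U'$, define
\[
f_*\Phi:\Sigma^{U'}\to P,\qquad f_*\Phi(g)=\Phi(g\circ f).
\]
Since $\Sigma$ is non-abelian and simple, we have two facts:
\begin{enumerate}[label=(F\arabic*)]\itemsep0em
\item The kernel of $\Phi$ is the product of the inactive factors. Hence $f_*\Phi$ depends only on the restriction of $f$ to the active set, and the active set of $f_*\Phi$ is the image of that of $\Phi$.
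\item If maps $f_1,\dots,f_r$ separate the points of $U$, then the images of the $(f_i)_*\Phi$ generate the image of $\Phi$. This follows from $[\sigma_V,\sigma'_{V'}]=[\sigma,\sigma']_{V\cap V'}$.
\end{enumerate}

A {\em $P$-tiling} is a family of homomorphisms $\Phi_z:\Sigma^T\to P$, $z\in\Z^2$, such that:
\begin{enumerate}[label=(T\arabic*)]\itemsep0em
\item $\mathrm{east}_*\Phi_z=\mathrm{west}_*\Phi_{z+e_1}$ and $\mathrm{north}_*\Phi_z=\mathrm{south}_*\Phi_{z+e_2}$ for all $z$, and
\item $\Phi_z(\Alt(I)^T)$ commutes with $\Phi_{z'}(\Alt(I')^T)$ for all $z,z'$ and all disjoint triples $I,I'\subset\{1,\dots,6\}$.
\end{enumerate}
It is {\em trivial} if every $\Phi_z$ is trivial. It has {\em period} $M\ge1$ if $\Phi_z$ depends only on $z\bmod M$. By (T1) and (F1), a tile active at $z$ matches some active tile at each neighbor of $z$. In particular, a nontrivial $P$-tiling has active tiles at every vertex.

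\begin{lemma}\label{lem:constant}
Let $(\Phi_z)$ be a $P$-tiling, where $P$ is simple and is generated by the images of the $\Phi_z$ with $z$ in a subset $Z\subset\Z^2$. Let $f_z:T\to U$, $z\in Z$, be maps such that $\Psi=(f_z)_*\Phi_z$ does not depend on $z$. Then there is $u\in U$ such that $f_z(t)=u$ whenever $z\in Z$ and $t$ is active at $z$.
\end{lemma}

\begin{proof}
For $u\in U$, let $P_u$ be generated by the elements $\Phi_z(\alpha_{\{t\}})$, where $z\in Z$, $f_z(t)=u$, and $\alpha$ is a $3$-cycle. These subgroups generate $P$. Take such generators $g=\Phi_z(\alpha_{\{t\}})$ of $P_u$ and $g'=\Phi_{z'}(\beta_{\{t'\}})$ of $P_{u'}$, where $u\ne u'$. Choose $\sigma\in\Sigma$ so that $\sigma\alpha\sigma^{-1}$ and $\beta$ have disjoint supports, and put $h=\Psi(\sigma_{\{u\}})$. Computing at $z$, we find $hgh^{-1}=\Phi_z((\sigma\alpha\sigma^{-1})_{\{t\}})$, which commutes with $g'$ by (T2). Computing at $z'$, we find that $h$ commutes with $g'$. Therefore $g$ commutes with $g'$.

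So the $P_u$ are pairwise commuting normal subgroups. The simple group $P$ is generated by perfect subgroups, hence is non-abelian. Thus only one $P_u$ is nontrivial.
\end{proof}

\begin{lemma}\label{lem:aperiodic}
If $P$ is finite, then every periodic $P$-tiling is trivial.
\end{lemma}

\begin{proof}
Suppose not. Among all nontrivial periodic tilings with values in finite groups, choose one with the least period $M$. Replace $P$ by the subgroup generated by the images of the $\Phi_z$, and then by a simple quotient. The tiling remains nontrivial. We will construct a nontrivial $P$-tiling of period $M/2$.

\smallskip\noindent{\em Positions modulo $2$.}
Let $f_z(t)\in(\Z/2)^2$ be the parity of $t$ minus $z$. For adjacent $z$ and $z'$, the maps $f_z$ and $f_{z'}$ are the same function of the color of the common edge. By (T1), $(f_z)_*\Phi_z$ is independent of $z$. By Lemma \ref{lem:constant}, after translating the tiling, every tile active at $z$ has parity $z\bmod 2$. In particular, $M$ is even.

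\smallskip\noindent{\em Positions modulo $4$.}
Consider the connected subgraph of the grid formed by the odd rows and the odd columns. Its vertex set is $Z=\Z^2\setminus2\Z^2$. A signal $(c,p)$ on one of its edges has an {\em offset} in $(\Z/4)^2$, defined as
\begin{align*}
&(c-x,\ 1+2p-y)&&\text{on the edge from $(x,y)$ to $(x+1,y)$, for $y$ odd},\\
&(1+2p-x,\ c-y)&&\text{on the edge from $(x,y)$ to $(x,y+1)$, for $x$ odd}.
\end{align*}
A tile active at $z=(x,y)\in Z$ gives the same offset to all edges of this subgraph at $z$. Indeed, by the table, the common value is
\[
(1+2p',1+2p)-z,\qquad (1+2p',2k)-z,\qquad\text{or}\qquad (2k,1+2p)-z,
\]
according as $z$ is congruent to $(1,1)$, $(1,0)$ or $(0,1)$ modulo $2$. Denote this value by $f'_z(t)$, and define $f'_z$ arbitrarily on inactive tiles. By (T1), (F1) and connectedness, $(f'_z)_*\Phi_z$ is independent of $z\in Z$.

All four neighbors of a vertex of $2\Z^2$ lie in $Z$. So, by (F2) and (T1), the images of the $\Phi_z$ with $z\in Z$ generate $P$. Lemma \ref{lem:constant} shows that all active tiles on $Z$ have the same offset. Its coordinates are even. After translating the tiling by a vector of $2\Z^2$, we may assume that it is zero.

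\smallskip\noindent{\em Rescaling.}
Let $t$ be active at $(2x,2y)$. The tiles active at $(2x-1,2y)$ and at $(2x+1,2y)$ are horizontal. As their offset is zero, they have $k\equiv y$, and they have $p'\equiv x-1$ and $p'\equiv x$, respectively.

Suppose that $y$ is odd. Then the condition in the table forces the west and east counters of $t$ to have the parities of $x-1$ and $x$. Hence the junction of $t$ is a cross if $x$ is odd, and is vertical if $x$ is even. Exchanging the coordinates, we see that it is horizontal if $x$ is odd and $y$ is even. Consequently, replacing the parity of $t$ by $(x,y)\bmod2$ produces another tile, which we call $r_{(x,y)}(t)$.

Extend $r_z$ arbitrarily to inactive tiles, and set $\Phi'_z=(r_z)_*\Phi_{2z}$. This family is nontrivial, has period $M/2$, and satisfies (T2). The tiles active at $2z+e_1$ have $\ew=\ee$, so
\[
\ee_*\Phi_{2z}=\ew_*\Phi_{2z+e_1}=\ee_*\Phi_{2z+e_1}=\ew_*\Phi_{2z+2e_1}.
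\]
The tiles active for $\Phi'_z$ all have parity $z\bmod 2$, and it follows that $\mathrm{east}_*\Phi'_z=\mathrm{west}_*\Phi'_{z+e_1}$. The other half of (T1) is symmetric. This contradicts the choice of $M$.
\end{proof}

The action in the next proof is by elements of a full group: the generators translate copies of $D$, or permute them according to the local tile.

\begin{proof}[Proof of Proposition \ref{prop:Q}]
Let $L$ be the group of tuples $(u_0,\dots,u_6)\in(\Z^2)^7$ with sum zero, and let $W=L\rtimes\Alt(\{0,\dots,6\})$. For $I\subset\{1,\dots,6\}$ and $z\in\Z^2$, let $\tau_I(z)\in L$ have entries $z$ in the positions in $I$, $-|I|z$ in position $0$, and $0$ elsewhere. Write $\tau=\tau_{\{1,\dots,6\}}$. Define $Q$ as the quotient of $\Sigma^T*W$ by the following finitely many relations:
\begin{enumerate}[label=(R\arabic*)]\itemsep0em
\item $\sigma_T\in\Sigma^T$ equals $\sigma\in W$, for each $\sigma\in\Sigma$.
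\item $\tau_{\{i\}}(e_1)$ and $\tau_{\{i\}}(e_2)$ commute with $\Alt(I)^T$, for each triple $I\subset\{1,\dots,6\}$ and each $i\in\{1,\dots,6\}\setminus I$.
\item For each function $g$ from the set of colors to $\Sigma$,
\[
g\circ\mathrm{east}=\tau(e_1)^{-1}(g\circ\mathrm{west})\,\tau(e_1),\qquad
g\circ\mathrm{north}=\tau(e_2)^{-1}(g\circ\mathrm{south})\,\tau(e_2).
\]
\end{enumerate}

The homomorphisms $\Phi_z(g)=\tau(z)^{-1}g\,\tau(z)$ form a $Q$-tiling. Indeed, (T1) follows from (R3). For (T2), let $g\in\Alt(I)^T$ and $g'\in\Alt(I')^T$, where $I,I'$ are disjoint triples, and put $h=\tau_I(z)\tau_{I'}(z')$. By (R2), $\Phi_z(g)=h^{-1}gh$ and $\Phi_{z'}(g')=h^{-1}g'h$. These commute, since $g$ and $g'$ do.

In a finite quotient of $Q$ this tiling becomes periodic, so $\Sigma^T$ has trivial image by Lemma \ref{lem:aperiodic}. By (R1) and simplicity, so does $\Alt(\{0,\dots,6\})$. For $i\neq j$, let $z_{ij}\in L$ have entries $z$ in position $i$, $-z$ in position $j$, and $0$ elsewhere. For a given $z$, these elements are conjugate under the alternating group, so they have the same image. As $z_{01}+z_{12}=z_{02}$, this image is trivial. The $z_{ij}$ generate $L$. Hence every finite quotient of $Q$ is trivial.

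Give $\Omega=D\times\{0,\dots,6\}$ the product of Haar measure and the uniform measure. Let $u\in L$, $\sigma\in\Alt(\{0,\dots,6\})$ and $g\in\Sigma^T$ act by
\[
u\cdot(\xi,i)=(\xi+u_i,i),\qquad \sigma\cdot(\xi,i)=(\xi,\sigma i),\qquad g\cdot(\xi,i)=\big(\xi,\,g(t(\xi))\,i\big).
\]
These maps preserve the measure. Relation (R1) is clear, (R2) holds because the maps involved have disjoint supports, and (R3) follows from \eqref{eq:match}. So $Q$ acts on $\Omega$. The orbit of $(\xi,i)$ is $(\xi+\Z^2)\times\{0,\dots,6\}$, and the action is ergodic since $\Z^2$ is dense in $\Z_2^2$. Each generator changes $\xi$ by a bounded vector of $\Z^2$. Conversely, a fixed finite subset of $W$ suffices to change $i$ arbitrarily, or to change $\xi$ by $\pm e_1$ or $\pm e_2$. Thus each Schreier graph is quasi-isometric to $\Z^2$.
\end{proof}

\subsection{A Rips construction inside an arithmetic lattice}

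\begin{lemma}\label{lem:building}
For every finitely presented group $Q$, there are $q\ge3$ and an exact sequence
\[
1\to K\to\Pi\to Q\to1,
\]
where $K$ is infinite and finitely generated, and a finite index subgroup of $\Pi$ acts freely and cocompactly on $I_{8,q}$.
\end{lemma}

\begin{proof}
Choose a finite presentation of $Q$ whose relators are positive words of length $2$ or $3$, and in which each generator is the first letter of a relator of length $2$. One obtains it by subdividing relators and adding inverses as new generators.

\smallskip\noindent{\em The alphabet.}
Our letters will have a {\em class} in $\Z/2$ and a class-preserving inversion $y\mapsto\bar y$. Let $p\geq 1$ be at least the total length of the relators. For each generator $g$ of $Q$ and each $c\in\Z/4$, take $p$ letters $x$ with {\em label} $g$, with $c(x)=c$, and of class $c+1\bmod 2$. List all these letters as $x_1,\dots,x_s$, and add distinct formal inverses $\bar x_1,\dots,\bar x_s$. These $2s$ letters are {\em special}. For a large integer $m$, add {\em plain} letters $a_j=\bar a_j$, $j\in\Z/4m$, where $a_j$ has class $j\bmod 2$. Each class contains $q=2m+s$ letters.

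A word is {\em alternating} if consecutive letters have different classes. A {\em corner} is an alternating word $yz$ of length two, considered up to the identification $yz\sim\bar z\bar y$. We will construct a set $\cR$ of alternating words of length $8$, closed under cyclic permutation and inversion, such that
\begin{equation}\label{eq:design}
\text{each alternating word of length two begins exactly one word of $\cR$.}
\end{equation}
Each word below is added together with its cyclic permutations and their inverses.

\begin{enumerate}[label=(\alph*)]
\item For $1\le i\le s$ and $j\equiv c(x_i)\bmod4$, add
\[
x_i\,a_j\,\bar x_i\,a_j\,a_{j+4i-3}\,a_{j+8i-4}\,a_{j+4i-3}\,a_j .
\]
This cyclic word equals its inverse. It uses four corners: $x_ia_j$, $\bar x_ia_j$, and two corners of plain letters whose indices differ by $4i-3$ and $4i-1$. For $m>2s$, no corner is used by two of these cyclic words.

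\item Consider the words $x_i\bar x_{i'}$, where $x_i$ and $x_{i'}$ have the same label and have classes $0$ and $1$, respectively. Consider also, for each relator of $Q$, one alternating word in $x_1,\dots,x_s$ whose labels spell that relator. By the choice of $p$, the latter words can be chosen so that no letter occurs twice among them. No corner occurs twice in the resulting list. Append plain letters to each word in the list to get an alternating word of length $8$, and add it.

\item For each corner $yz$ of two special letters which is still unused, add an alternating word $y\,z\,a\,\bar z\,\bar y\,b\,b'\,b$ with $a,b,b'$ plain. This cyclic word equals its inverse, and uses the four corners $yz$, $za$, $\bar yb$ and $bb'$.
\end{enumerate}

The number of plain letters to be chosen in (b) and (c) does not depend on $m$. Each of them is adjacent to $x_i$ or $\bar x_i$ for at most one $i$. For large $m$, we can therefore choose their indices at mutual distance greater than $4s$ in $\Z/4m$, and so that a letter $a_j$ adjacent to $x_i$ or $\bar x_i$ has $j\equiv c(x_i)+2\bmod4$. With these choices, each alternating word of length two begins at most one of the words added so far.

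By closure under inversion and cyclic permutation, equally many of these words begin with $x_i$ and with $\bar x_i$. All corners of two special letters have been used. So there are as many unused corners $x_ia$ as unused corners $\bar x_ib$, with $a,b$ plain.

\begin{enumerate}[label=(\alph*),start=4]\itemsep0em
\item Pair these corners off, and add $(x_i\,a\,\bar x_i\,b)^2$ for each pair.
\item For each unused corner $ab$ of two plain letters, add $(ab)^4$.
\end{enumerate}
These cyclic words equal their inverses and use only the indicated corners. Now \eqref{eq:design} holds.

\smallskip\noindent{\em The exact sequence.}
Let $\Pi$ be generated by the letters, subject to the relations $y\bar y=1$ and $\cR$. Let $K$ be the subgroup generated by the plain letters. Sending plain letters to $1$ and each $x_i$ to its label kills all the relators, so it defines an epimorphism $\Pi\to Q$.

By (b), the coset $Kx_i$ depends only on the label of $x_i$. By (a), $x_ia_jx_i^{-1}\in K$ when $j\equiv c(x_i)\bmod 4$. Each label occurs with every value of $c$, so $x_iKx_i^{-1}\subset K$ for all $i$. The relators of length $2$ give, for each label, a letter $x_i$ with that label and a letter $x_{i'}$ such that $x_ix_{i'}\in K$. Then $x_i^{-1}Kx_i=x_{i'}Kx_{i'}^{-1}\subset K$. So $x_i$ normalizes $K$, as does every letter in $Kx_i$. Hence $K$ is normal. In $\Pi/K$, letters with the same label are equal and the relators of $Q$ hold. Therefore $\Pi/K\cong Q$.

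\smallskip\noindent{\em The building.}
Define a complex $X$ with vertices $v_l$, $l\in\Z/8$. For each letter $y$ of class $l\bmod2$, it has an edge $(l,y)$ from $v_l$ to $v_{l+1}$. For each $y_0\cdots y_7\in\cR$ with $y_0$ of class $0$, it has an octagon attached along $(0,y_0)\cdots(7,y_7)$. By \eqref{eq:design}, every link is $K_{q,q}$. So the universal cover of $X$ is $I_{8,q}$.

Sending the letters of class $i$ to $s_i$ defines an epimorphism from $\Pi$ to the dihedral group $\langle s_0,s_1\mid s_0^2,s_1^2,(s_0s_1)^4\rangle$, whose Cayley graph is an $8$-cycle. Take the corresponding cover of the presentation complex, collapse the bigons $y\bar y$, and discard repeated $2$-cells. The result is $X$. Hence $\pi_1(X)$ has index $8$ in $\Pi$. Finally, the loop $(0,a_0)(0,a_2)^{-1}$ makes the angle $\pi$ at both of its vertices. It is therefore a closed geodesic in the locally $\mathrm{CAT}(-1)$ complex $X$, and $a_0a_2\in K$ has infinite order.
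\end{proof}

\begin{lemma}\label{lem:arith}
Let $q\ge3$ and $n\ge 8q-6$. Some standard uniform lattice of isometries of $\HH^n$ contains a geometrically finite subgroup $C$ which acts properly and cocompactly on $I_{8,q}$.
\end{lemma}

\begin{proof}
Let $u_i\in\R^{2,1}$, $i\in\Z/8$, be the outward unit normals of a regular right-angled octagon with center $o$. Then
\[
\langle u_i,u_{i+d}\rangle=(2+\sqrt2)\cos(\pi d/4)-(1+\sqrt2).
\]
For $d=0,\dots,4$, these numbers are $1$, $0$, $-1-\sqrt2$, $-2-2\sqrt2$ and $-3-2\sqrt2$. Their Galois conjugates $(2-\sqrt2)\cos(3\pi d/4)+(\sqrt2-1)$ form a positive semidefinite matrix. Write $\R^{n,1}=\R^{2,1}\oplus\R^{n-2}$, and let $E$ be the $\Z[\sqrt2]$-span of the $u_i$ and an orthonormal basis of $\R^{n-2}$. Then $E$ is an integral quadratic lattice of rank $n+1$ whose conjugate form is positive definite. So its isometries preserving $\HH^n$ form a standard uniform lattice.

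Choose distinct vectors $f_{i,j}$, for $i\in\Z/8$ and $1\le j\le q-1$, from the orthonormal basis. Put $f_{i,0}=u_i$ and
\[
w_{i,j}=f_{i,j-1}-f_{i,j}\qquad(1\le j\le q-1).
\]
These vectors satisfy $\langle w_{i,j},w_{i,j}\rangle=2$, so the reflections $r_{i,j}$ in them preserve $E$. Let $C$ be the group they generate. We have $\langle w_{i,j},w_{i,j+1}\rangle=-1$, and $\langle w_{i,1},w_{i',1}\rangle<-2$ when $i'\ne i,i\pm1$. All other pairs are orthogonal. For small $\varepsilon>0$, the timelike vector $o+\varepsilon\sum_{i,j}jf_{i,j}$ has negative product with every $w_{i,j}$. Hence the inequalities $\langle\,\cdot\,,w_{i,j}\rangle\le0$ define a finite-sided Coxeter polyhedron in $\HH^n$. By the theory of hyperbolic reflection groups \cite{Vin}, it is a fundamental domain for $C$, and $C$ has the corresponding Coxeter presentation. In particular, $C$ is geometrically finite.

Let $S_i=\langle r_{i,j}:j\ge1\rangle\cong\Sym(q)$ and $B=\langle r_{i,j}:i\in\Z/8,\ j\ge2\rangle\cong\Sym(q-1)^8$. Form the octagon of finite groups with face group $B$, edge groups $\langle B,S_i\rangle$ and vertex groups $\langle B,S_i,S_{i+1}\rangle$. Each Coxeter relation of $C$ lies in a vertex group, so the direct limit is $C$. Thus $C$ acts properly and cocompactly on the simply connected development \cite[Chapter II.12]{BH}. Each vertex group is $S_i\times S_{i+1}\times\Sym(q-1)^6$, so each link is $K_{q,q}$. The development is therefore $I_{8,q}$.
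\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rips}]
Take $q$, $\Pi$ and $K$ from Lemma \ref{lem:building}, and let $n\ge8q-6$. Take $C$ from Lemma \ref{lem:arith}, and let $\Ga_1<G$ be a torsion-free finite index subgroup of the lattice containing it. By Theorem \ref{thm:Hag}, some finite index subgroup $A$ of $C\cap\Ga_1$ can be identified with a finite index subgroup of $\Pi$. By Theorem \ref{thm:BHW}, some finite index subgroup $\Ga<\Ga_1$ retracts onto $A$. Let $\theta$ be the composition
\[
\Ga\to A\hookrightarrow\Pi\to Q.
\]
Then $\theta(A)$ has finite index in $Q$. The group $N=A\cap\ker\theta$ has finite index in $K$, so it is finitely generated and infinite. Being normal in the non-elementary group $A$, it is non-elementary.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

We first show that a homomorphism from $N$ to an arbitrary lattice inherits the symmetries coming from $A$. The reduction modulo primes below is a classical device, going back to Malcev; compare Bass--Lubotzky \cite{BL}.

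\begin{lemma}\label{lem:inner}
Let $N$ be a finitely generated normal subgroup of a group $A$, and suppose that $A/N$ has no proper subgroup of finite index. Let $\La<G$ be a lattice, and let $\rho:N\to\La$ be a homomorphism whose image contains a loxodromic element. Then, for every $a\in A$, there is $\lambda\in\La$ such that
\[
\rho(a\nu a^{-1})=\lambda\rho(\nu)\lambda^{-1}\qquad\text{for all }\nu\in N.
\]
\end{lemma}

\begin{proof}
Write $\rho_a(\nu)=\rho(a\nu a^{-1})$. For any group $F$, the group $A/N$ acts by precomposition on the conjugacy classes of homomorphisms $N\to F$. By hypothesis, each finite orbit of this action is a single point. So it suffices to show that the $\rho_a$ fall into finitely many $\La$-conjugacy classes.

The matrix entries of $\rho(N)$ generate a finitely generated subring $R\subset\R$. The maximal ideals $\mathfrak m$ of $R$ have finite residue fields, and their intersection is zero. Since $N$ is finitely generated, there are only finitely many homomorphisms $N\to\GL_{n+1}(R/\mathfrak m)$. By the first paragraph, $\rho_a$ and $\rho$ are conjugate modulo every $\mathfrak m$. Hence $\rho_a(\nu)$ and $\rho(\nu)$ have the same characteristic polynomial, and
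\[
\ell(\rho_a(\nu))=\ell(\rho(\nu))\qquad\text{for all }a\in A,\ \nu\in N.
\]

Fix a finite generating set $S$ of $N$ containing an element $s_0$ with $\rho(s_0)$ loxodromic. By Theorem \ref{thm:BF}, there are a constant $c'$, independent of $a$, and points $x_a\in\HH^n$ such that $d(x_a,\rho_a(s)x_a)\le c'$ for all $s\in S$. If a point lies deep enough in a cusp of $\La$, then all elements of $\La$ moving it by at most $c'$ belong to the cusp group, and none of them is loxodromic. But $\rho_a(s_0)$ is loxodromic. So the points $x_a$ project into a compact subset of $\La\backslash\HH^n$.

After conjugating each $\rho_a$ by an element of $\La$, we may thus assume that the $x_a$ lie in a compact subset of $\HH^n$. As $\La$ is discrete, only finitely many possibilities remain for the tuple $(\rho_a(s))_{s\in S}$.
\end{proof}

\begin{lemma}\label{lem:obstruction}
Let $\Ga<G$ be discrete and torsion-free, and let $N\lhd A$ be subgroups of $\Ga$. Suppose that $N$ is finitely generated and non-elementary, and that $A/N$ has no proper subgroup of finite index. If $N<H<\Ga$ and $H\in\cL$, then $A<H$.
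\end{lemma}

\begin{proof}
Let $\La_j$ be lattices converging to $H$, and let $\rho_j:N\to\La_j$ be given by Lemma \ref{lem:lift}. Choose loxodromic elements $\nu_1,\nu_2\in N$ with no common fixed point at infinity. For large $j$, the element $\rho_j(\nu_1)$ is loxodromic. Fix $a\in A$. Lemma \ref{lem:inner} provides $\lambda_j\in\La_j$ such that
\begin{equation}\label{eq:conj}
\rho_j(a\nu a^{-1})=\lambda_j\rho_j(\nu)\lambda_j^{-1}\qquad\text{for all }\nu\in N.
\end{equation}

Fix $o\in\HH^n$ and put $y_j=\lambda_j^{-1}o$. For $i=1,2$, the distances
\[
d(y_j,\rho_j(\nu_i)y_j)=d(o,\rho_j(a\nu_ia^{-1})o)
\]
are bounded. An accumulation point of $(y_j)$ at infinity would therefore be fixed by both $\nu_1$ and $\nu_2$. Hence $(\lambda_j)$ is bounded, and a subsequence converges to some $\lambda\in H$.

By \eqref{eq:conj}, the element $a^{-1}\lambda\in\Ga$ centralizes $N$. It fixes the attracting and repelling points of $\nu_1$ and $\nu_2$, so it has a fixed point in $\HH^n$. Since $\Ga$ is discrete and torsion-free, $a=\lambda\in H$.
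\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Let $Q$ and its action on $\Omega$ be given by Proposition \ref{prop:Q}. For large $n$, take $\Ga$, $A$, $\theta$ and $N$ from Proposition \ref{prop:rips}. As $Q$ has no proper subgroup of finite index, $\theta(A)=Q$ and $A/N\cong Q$. Let $\Ga$ act on $\Omega$ through $\theta$, and let $\mu$ be the induced IRS. It is ergodic, and it is carried by the conjugates of the stabilizers $\Ga_\omega$, $\omega\in\Omega$.

Since $\Ga$ is uniform, $\Ga_\omega\backslash\HH^n$ is quasi-isometric to the Schreier graph of the orbit $\Ga\omega=Q\omega$, and hence to $\R^2$. This proves (i).

The group $\Ga_\omega$ contains $N$, which acts trivially on $\Omega$. It does not contain $A$, because $A\omega=Q\omega$ is infinite. By Lemma \ref{lem:obstruction}, $\Ga_\omega\notin\cL$. The set $\cL$ is invariant under conjugation, so (ii) follows. Thus $\mu(\cL)=0$, whereas every co-sofic IRS gives $\cL$ full measure.
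\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
Let $Q$ be Houghton's group of permutations of three disjoint copies of $\mathbb N$ which are eventually translations on each copy. It is finitely presented \cite{Brown}. It maps onto $\Z^2$, with kernel the group of finitely supported permutations, so it is elementary amenable. The finitely supported even permutations form an infinite simple subgroup $P$.

For large $n$, take $\Ga$, $A$, $\theta$ and $N$ from Proposition \ref{prop:rips}, and let $H=\ker\theta$. Then $\Ga/H$ embeds in $Q$ and is elementary amenable. The group $P$ has no proper subgroup of finite index, so it lies in $\theta(A)$. Therefore $A'=A\cap\theta^{-1}(P)$ satisfies $A'/N\cong P$. Since $H$ contains $N$ but not $A'$, Lemma \ref{lem:obstruction} gives $H\notin\cL$. Hence the IRS induced by $H$ gives $\cL$ measure zero.
\end{proof}

\begin{remark}
The random Schreier graph underlying Theorem \ref{thm:plane} does have finite approximations. Declare $(\xi,i)$ and $(\xi',i')$ equivalent if $\xi$ and $\xi'$ agree outside the lowest $k$ binary digits of each coordinate. The classes have $7\cdot4^k$ elements, and each generator of $\Ga$ moves only a set of measure $O(2^{-k})$ out of its class. So the random graph is hyperfinite, and it is a Benjamini--Schramm limit of finite labeled graphs. It is only the passage to complete hyperbolic orbifolds of finite volume that fails.
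\end{remark}

\begin{remark}\label{rem:dim}
Our proofs work for $n\ge8q-6$, where $q$ can be computed from a presentation of $Q$. This bound is large, and we do not decide whether the theorems hold in small dimensions. The dimension enters only through Proposition \ref{prop:rips}; Lemma \ref{lem:obstruction} is valid for all $n\ge2$.
\end{remark}

\end{document}
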